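# Continuation past blow-up and loss of mass for the supercritical stochastic heat equation with rough initial conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the stochastic heat equation on $\mathbb R$ with space–time white noise and coefficient $u^\gamma$, $\gamma>3/2$, the range in which solutions blow up. We prove that the solutions for Lipschitz truncations of the coefficient converge in probability, at all times, to a limit that does not depend on the truncations. For bounded integrable data, this limit solves the equation up to a nonnegative defect measure. The defect lives on a closed set of times of dimension at most $D/2$, where $D=(2\gamma-3)/(2\gamma-2)$. It cannot be avoided: without it, no nonnegative weak solution exists on any deterministic time interval. Space–time moments are finite exactly below the order $4\gamma-3$. The initial condition may also be a measure with growing tails. Its part of local dimension greater than $D$ is attained, and its part of local dimension less than $D$ disappears at once.

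## 1. Introduction

Consider the stochastic heat equation

$$
\Big(\frac{\partial}{\partial t}-\frac12\frac{\partial^2}{\partial x^2}\Big)u(t,x)=\rho(u(t,x))\,\dot W(t,x),\qquad u(0,\cdot)=\mu, \tag{1.1}
$$

where $t>0$, $x\in\mathbb R$ and $\dot W$ is space–time white noise. When $\rho$ is globally Lipschitz, its solution theory is well developed. Bounded initial data are treated by Walsh [22], and measures by Bertini and Cancrini [4] and Conus, Joseph, Khoshnevisan and Shiu [9]. Chen and Dalang [6] constructed a unique global solution, with all moments finite, whenever

$$
\int_{\mathbb R}e^{-cx^2}|\mu|(dx)<\infty\qquad\text{for all }c>0. \tag{1.2}
$$

The basic example beyond the Lipschitz class is $\rho(u)=u^\gamma$ with $\gamma>1$ and $u\ge0$. On a bounded interval or a circle, solutions are global for $\gamma<3/2$ (Mueller [15]) and for $\gamma=3/2$ (Salins [19]). They blow up with positive probability for large $\gamma$ (Mueller and Sowers [17]), and in fact for every $\gamma>3/2$ (Mueller [16]). Later work treats unbounded domains [8], drifts that prevent or promote explosion [18, 20], and local existence in critical spaces of rough data [1]. These works either exclude explosion or stop at the explosion time. To our knowledge, it was not known whether (1.1) determines an evolution after that time, even for smooth, compactly supported data.

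In this paper we show that it does, for every $\gamma>3/2$. Truncate $u^\gamma$ above a level $n$, in an essentially arbitrary way, and take the solution given by [6]. We prove that these solutions converge in probability as $n\to\infty$, and that the limit forgets the truncations (Theorem 2.3).

The limit has an unexpected feature. In each truncated equation the total mass is a martingale, but in the limit mass is destroyed at the singularities, along individual sample paths. No continuation can avoid this loss (Theorem 2.6). We also find the exact order of the tails and bound the dimension of the singular times (Theorem 2.7).

Finally, we find how rough the initial measure can be. The threshold is the dimension $D=(2\gamma-3)/(2\gamma-2)$. In particular, the Dirac mass, a central example in [6], produces the zero solution.

The difficulty is that mass which reaches the level $n$ might come back in a way that depends on the truncation. This problem is critical: the flux of mass through every scale is of order one, so counting high peaks gives no small factor. We obtain smallness in three steps.

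1. A mass $K\ell^D$ in an interval of length $\ell$, with $K$ large, can be deleted at a cost much smaller than its mass.
2. Every peak has a chance, independent of its scale, of growing into such a concentration. After the concentrations are deleted, the weighted number of peaks is therefore summable over all scales.
3. Hence some scale has almost no peaks. At that scale we insert an absorption that prevents blow-up and removes almost nothing.

Several ideas have precedents. The picture of blow-up as a cascade of rescaled peaks is from [16, 17], and the control of explosion by strong absorption is studied in [18]. Continuation by monotone approximation goes back to Baras and Cohen [2]. Brezis and Friedman [5] and Baras and Pierre [3] showed that singular data can be lost in deterministic equations with absorption. Steps 1 and 2 resemble the reason why random fractals have zero Hausdorff measure in their own dimension [12]. The proof of loss of mass has the logic of proofs of gelation [11], and the estimate of singular times follows Leray's scheme [13].

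Section 2 states the results. Section 3 proves convergence for bounded data, and Section 4 treats loss of mass and moments. Section 5 deals with rough data and singular times. Two standard estimates are proved in the Appendix.

## 2. Main results

Throughout, $\gamma>3/2$ and

$$
a=\frac1{2\gamma-2},\qquad D=1-a,\qquad q=4\gamma-3 .
$$

Then $0<D<1$ and $q>2\gamma$. For $\rho(u)=u^\gamma$, the equation is invariant under

$$
u(t,x)\mapsto \ell^{a}u(\ell^2t,\ell x). \tag{2.1}
$$

Thus a peak of width $\ell$ has natural lifetime $\ell^2$, height $\ell^{-a}$ and mass $\ell^D$.

Let $G_t(x)=(2\pi t)^{-1/2}e^{-x^2/2t}$ and $J_0(t,x)=(G_t*\mu)(x)$. We write $\|\cdot\|_r$ for the norm of $L^r(\mathbb R)$, and $\|\mu\|_1$ for total mass. Let $\mathcal M_{H,+}$ be the set of nonnegative measures satisfying (1.2), and $\mathcal B$ the set of nonnegative, bounded, integrable functions. For a horizon $T$, let $\mathbf m=P\otimes dt\otimes dx$ on $\Omega\times[0,T]\times\mathbb R$. The filtration satisfies the usual conditions.

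### 2.1. Existence and uniqueness of the limit

**Definition 2.1.** For $n>0$, an *$n$-truncation* is a globally Lipschitz function $\rho_n$ that vanishes on $(-\infty,0]$, equals $z^\gamma$ on $[0,n]$, and satisfies $|\rho_n(z)|\le z^\gamma$ for $z\ge n$. We denote by $u_n^\mu$, or $u_n$, the solution of (1.1) with $\rho=\rho_n$.

Examples are $(z\wedge n)^\gamma$, $z(z\wedge n)^{\gamma-1}$, and truncations that switch the noise off above $2n$.

**Definition 2.2.** The lower local dimension of $\mu$ at $x$ is
$$d(\mu,x)=\liminf_{r\downarrow0}\frac{\log\mu([x-r,x+r])}{\log r}.$$
Let $\mu_>$ and $\mu_<$ be the restrictions of $\mu$ to $\{d(\mu,\cdot)>D\}$ and $\{d(\mu,\cdot)<D\}$. We call $\mu$ *noncritical* if $\mu=\mu_>+\mu_<$.

Every absolutely continuous $\mu$ is noncritical, with $\mu_>=\mu$.

**Theorem 2.3 (Continuation past blow-up).** *Let $\mu\in\mathcal M_{H,+}$ be noncritical. There is a nonnegative adapted process $u^\mu$ such that, for every sequence of truncations and every $t>0$,*

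$$
u_n^\mu(t)\longrightarrow u^\mu(t)\quad\text{in }L^1_{\rm loc}(\mathbb R),\text{ in probability.}
$$

*Moreover:*

1. *$u^\mu=u^{\mu_>}$, and $u^\mu(t)\to\mu_>$ vaguely, in probability, as $t\downarrow0$.*
2. *$u^\mu$ is nondecreasing in $\mu$, and $E|u^\mu(t)-u^{\mu'}(t)|\le G_t*|\mu-\mu'|$ a.e.*
3. *For $0<s<t$, $u^\mu(t)$ is also the limit obtained by starting at time $s$ from $u^\mu(s)$. In particular, $u^\mu$ is a Markov process.*
4. *If $\mu\in\mathcal B$, then $u^\mu$ agrees with the classical solution before its explosion time.*

**Example 2.4.** Lebesgue measure gives a global solution that attains its initial condition. The Dirac mass gives $u\equiv0$. Put $\gamma_*=1+\frac{\log3}{2\log(3/2)}\approx2.35$. The standard Cantor measure is attained if $\gamma<\gamma_*$ and gives $u\equiv0$ if $\gamma>\gamma_*$.

### 2.2. Loss of mass, moments and singular times

**Definition 2.5.** Let $f\in\mathcal B$. A *weak solution on $[0,T]$ with absorption $b$* is a predictable field $v\ge0$ with the following properties. The field $b\ge0$ is predictable, $\int_0^T\!\int(v+v^{2\gamma}+b)<\infty$ a.s., and for all $\varphi\in C_b^2(\mathbb R)$ and $t\le T$, a.s.,

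$$
\langle v(t),\varphi\rangle=\langle f,\varphi\rangle+\int_0^t\!\!\int\big(\tfrac12v\varphi''-b\varphi\big)\,dx\,ds+\int_0^t\!\!\int v^\gamma\varphi\,dW .
$$

**Theorem 2.6 (Loss of mass is unavoidable).** *If $f\in\mathcal B$ is not zero and $T>0$, there is no weak solution on $[0,T]$ with $b=0$.*

In particular, the classical solution explodes before any given positive time with positive probability. This gives a new proof of the phenomenon of [16], on the line.

**Theorem 2.7.** *Let $f\in\mathcal B$ be nonzero, let $T>0$, and let $u$ be the version of $u^f$ defined in (3.4) below.*

1. *We have $\int u^{2\gamma}d\mathbf m\le C_\gamma T^{D/2}\|f\|_1$. There is a random measure $\kappa\ge0$ such that*
$$
\partial_tu=\tfrac12\partial_x^2u+u^\gamma\dot W-\kappa,\qquad u(0)=f,
$$
*in the sense of distributions, and $0<E\kappa([0,T]\times\mathbb R)\le\|f\|_1$.*
2. *There are $c,C>0$ such that, for all large $z$,*
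$$
c\,z^{-q}\le \mathbf m\{u>z\}\le C\,z^{-q}.
$$
*Hence, for $r\ge1$, $\int u^r d\mathbf m<\infty$ if and only if $r<4\gamma-3$.*
3. *Let $\Sigma$ be the closed set of times having no neighbourhood $V$ such that $u$ is bounded on $V\times\mathbb R$. Almost surely, $\kappa$ is carried by $\Sigma\times\mathbb R$ and $\dim_H\Sigma\le D/2$.*

**Remark 2.8.** We do not treat measures that charge the set $\{d(\mu,\cdot)=D\}$, and we do not prove a matching lower bound on $\dim_H\Sigma$. Uniqueness in Theorem 2.3 means independence of the approximation. The equation in Theorem 2.7(1), with $\kappa$ unspecified, does not by itself determine $u$.

## 3. Proof of convergence for bounded data

### 3.1. The equation with absorption

We use the following standard facts. By conditioning, they also apply to random data given at a deterministic time.

**(P1)** We have $Eu_n=J_0$. On bounded time intervals, $(Eu_n^r)^{1/r}\le CJ_0$, where $C$ depends on $r$ and $\rho_n$ ([6, Theorem 2.4] and Lemma A.2). If $\mu$ is finite, then $\|u_n(t)\|_1$ is a continuous martingale with quadratic variation $\int_0^t\!\int\rho_n(u_n)^2$. If $\mu\in\mathcal B$, then $u_n$ is a.s. bounded on $[0,T]\times\mathbb R$, by Lemma A.1.

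**(P2)** Solutions with the same noise and the same Lipschitz noise coefficient are ordered if their initial measures are ordered [7, Theorem 1.1]. For data in $\mathcal B$, this remains true with ordered Lipschitz drifts ([21, Corollary 2.4], after smoothing the data). Comparison with $\mu\wedge\mu'$ and $\mu\vee\mu'$ gives

$$
E|u_n^\mu(t)-u_n^{\mu'}(t)|\le G_t*|\mu-\mu'| . \tag{3.1}
$$

**(P3)** If two Lipschitz equations have coefficients that agree on a range of values, their solutions agree until they leave that range.

**(P4)** The scaling (2.1) turns an $n$-truncation into an $n\ell^a$-truncation, and divides masses by $\ell^D$.

Fix $f\in\mathcal B$. Put $p=7\gamma$, so that $p>q$, and set $g_k(z)=k^{q-p}z^p$ for $k>0$. Let $v_{n,k}$ solve

$$
\partial_tv=\tfrac12\partial_x^2v+\rho_n(v)\dot W-g_k(v),\qquad v(0)=f. \tag{3.2}
$$

To construct it, truncate $g_k$. By (P2), the resulting solutions lie between $0$ and the bounded field $u_n$, so they stabilize by (P3). Thus $0\le v_{n,k}\le u_n$, the field $v_{n,k}$ increases with $k$, and

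$$
E\|v_{n,k}(t)\|_1+E\int_0^t\!\!\int g_k(v_{n,k})=\|f\|_1 . \tag{3.3}
$$

**Lemma 3.1.** *There is a field $v_k$, independent of the truncations, such that $P(v_{n,k}=v_k\text{ on }[0,T]\times\mathbb R)\to1$ for all $T$. It is a.s. bounded on $[0,T]\times\mathbb R$, and it is a weak solution with absorption $g_k(v_k)$.*

*Proof.* By (3.3), $\int|\rho_n(v_{n,k})|^7d\mathbf m\le k^{p-q}\|f\|_1$. The field $v_{n,k}$ is at most $\|f\|_\infty$ plus its stochastic convolution. Lemma A.1 therefore shows that $\sup v_{n,k}$ is tight, uniformly over all truncations. Now apply (P3). ∎

The fields $v_k$ increase with $k$, and $E\|v_k(t)\|_1\le\|f\|_1$. We define

$$
u=\lim_{k\to\infty}v_k . \tag{3.4}
$$

### 3.2. Three estimates

The first estimate says that concentrated mass has little influence.

**Lemma 3.2.** *For every $\varepsilon>0$ there is $K\ge1$ with the following property. Given $\ell,m>0$, there is $n_0$ such that*

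$$
E\big[\|u_n^{\mu+\lambda}(t)-u_n^{\mu}(t)\|_1\wedge1\big]\le\varepsilon\|\lambda\|_1\qquad(t\ge\ell^2,\ n\ge n_0)
$$

*for all $n$-truncations and all measures $\mu,\lambda\ge0$ such that $\|\mu+\lambda\|_1\le m$, $\lambda$ is carried by an interval of length $\ell$, and $\|\lambda\|_1\ge K\ell^D$.*

*Proof.* Write $U=u_n^{\mu+\lambda}$ and $w=U-u_n^\mu$. Then $0\le w\le U$ and $\|w(t)\|_1$ is a martingale, so it suffices to take $t=\ell^2$. Rescale so that the interval is $[0,1]$ and $t=1$. The cutoff $1$ becomes $R=\ell^{-D}$; we keep the names $m$ and $n$. We show that, for each $M\ge1$ and all large $n$,

$$
E[\|w(1)\|_1\wedge R]\le 2\|\lambda\|_1/M+C_M, \tag{3.5}
$$

where $C_M$ depends only on $M$ and $\gamma$. The lemma follows by choosing $M$ and then $K$.

Let $\phi(x)=e^{-|x|/M}$. Since $Ew(1)=G_1*\lambda$, we have $E\langle w(1),1-\phi\rangle\le2\|\lambda\|_1/M$. It remains to bound $E[X_1\wedge R]$, where

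$$
X_t=\langle U(t),\phi_t\rangle,\qquad \phi_t=G_{1-t}*\phi\le 1\wedge C\phi .
$$

The process $X$ is a nonnegative continuous martingale. Put $H_t=\int U1_{\{U>n\}}dx$. Hölder's inequality gives

$$
(X_t-H_t)_+^{2\gamma}\le\Big(\int\phi_t^{\frac{2\gamma-2}{2\gamma-1}}\Big)^{2\gamma-1}\int\rho_n(U)^2\phi_t^2\le C_M\frac{d\langle X\rangle_t}{dt}.
$$

By Tanaka's formula for $(y-X)_+$, the expected local time of $X$ at $y$ is at most $2y$. Hence

$$
E\int_0^1X_t1_{\{X_t\ge1,\,H_t\le1/2\}}dt\le C_ME\int_0^1X_t^{1-2\gamma}1_{\{X_t\ge1\}}d\langle X\rangle_t\le C_M\int_1^\infty y^{2-2\gamma}dy .
$$

The last integral is finite because $\gamma>3/2$. Since $E[X_t\wedge R]$ is nonincreasing in $t$,

$$
E[X_1\wedge R]\le C_M+R\int_0^1P(H_t>\tfrac12)\,dt .
$$

To bound the last term, use $H_t\le\|U(t)\|_2^2/n$. Stop when $\|U(t)\|_1$ reaches a level $m'>m$, which happens with probability at most $m/m'$. Up to that time, $\iint\rho_n(U)^2$ has mean at most $m'^2$. Since $\int_0^1\|G_t\|_2^2dt<1$, the mild equation and Itô's isometry give

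$$
\int_0^1P(H_t>\tfrac12)\,dt\le \frac m{m'}+\frac{4(m^2+m'^2)}n .
$$

This is at most $1/R$ if $m'$ and then $n$ are large, which proves (3.5). ∎

The second estimate says that a peak can grow into a concentration without becoming very high.

**Lemma 3.3.** *Let $K\ge1$, $L=2K+4$ and $c\in(0,1)$. There are $\theta,c'\in(0,1)$ with the following property. If $0\le f\le1_{[0,1]}$, $\int f\ge c$, $t_1\in[c,1]$ and $n\ge L$, then*

$$
P\big(u_n^{\theta f}\le L\text{ on }[0,t_1]\times\mathbb R,\ \ u_n^{\theta f}(t_1)\ge K+1\text{ on }[0,1]\big)\ge c' .
$$

*Proof.* There is $c_1=c_1(c)\le1/2$ such that $G_t*f\ge2c_1$ on $[c/2,1]\times[-1,2]$. Let $s\le c/2$, $t_2=t_1-s$ and $H=2K+2$. Let $y$ solve the $\rho_n$-equation from $\theta f$ with the additional drift

$$
b=(H/s)\,1_{[t_2,t_1]\times[-1,2]} .
$$

Write $y=\theta G_t*f+b^*+I$, where $b^*$ is the contribution of the drift and $I$ is the stochastic convolution. Then $0\le b^*\le H$, $b^*=0$ before $t_2$, and $b^*(t_1)\ge H/2$ on $[0,1]$.

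Let $\tau$ be the first time that $\|I(t)\|_\infty\ge c_1\theta$. Up to time $\tau$ we have $y\le2\theta$ before $t_2$, $y\le L$ everywhere, and $y\ge c_1\theta$ on the support of $b$. If $\tau>t_1$, then also $y(t_1)\ge K+1$ on $[0,1]$.

The expected mass of $y$ is $\theta\|f\|_1\le\theta$ before $t_2$, and at most $1+3H$ afterwards. Lemma A.1 therefore gives

$$
P(\tau\le t_1)\le C(c_1\theta)^{-7}\big[(2\theta)^{7\gamma-1}\theta+L^{7\gamma-1}(1+3H)s\big].
$$

Choose $\theta$ and then $s$ so that this is at most $1/2$.

The field $\xi=by^{-\gamma}1_{\{t\le\tau\}}$ satisfies $\iint\xi^2\le C(K,c)$. By Girsanov's theorem, $\dot W+\xi$ is a white noise under an equivalent measure $Q$. Up to time $\tau$, the field $y$ solves the driftless equation for this noise. The required probability is thus at least $Q(\tau>t_1)$, which is at least $\frac14e^{-C(K,c)}$ by the Cauchy–Schwarz inequality. ∎

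The third estimate bounds the absorbed mass in terms of peaks of natural size. For $\eta\in(0,1)$ and $z>0$, put $\Lambda_z=z^{q-1}/\eta$ and

$$
\mathcal R_zh(t)=\Lambda_z\int_0^te^{-\Lambda_z(t-s)}G_{t-s}*h(s)\,ds .
$$

This positive operator is a contraction on $L^1(\mathbf m)$ and on $L^\infty(\mathbf m)$. Let $\omega(y)=\min(y^{2\gamma},y^{\gamma p})$. A *dyadic* number is an integer power of $2$.

**Lemma 3.4.** *Let $v$ be either $v_k$, or a nonnegative solution of (3.2) from which mass is removed, in an adapted way, at finitely many deterministic times. For $z\ge4\|f\|_\infty$,*

$$
\mathbf m\{v>z\}\le\mathbf m\big\{\mathcal R_z\big(v-g_k(v)/\Lambda_z\big)>z/2\big\}+C_\gamma\sqrt\eta\int\omega(v/z)\,d\mathbf m . \tag{3.6}
$$

*Moreover, there are $\eta$, $A\ge1$ and $C$, depending only on $\gamma$, such that for every dyadic $z_0\ge4\|f\|_\infty$,*

$$
\int g_k(v)\,d\mathbf m\le Ck^{q-p}z_0^{p-1}T\|f\|_1+C\sum_{\substack{z\text{ dyadic}\\ z_0\le z\le Ak}}(z/k)^{p-q}\,O(v,z), \tag{3.7}
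$$

*where $O(v,z)=z^q\,\mathbf m\{\mathcal R_z(v\wedge Az)>z/4\}$.*

*Proof.* Write the equation in mild form with the kernel $e^{-\Lambda_zt}G_t$, and drop the removed mass. This gives

$$
v\le\|f\|_\infty+\mathcal R_z\big(v-g_k(v)/\Lambda_z\big)+I ,
$$

where $I$ is the stochastic convolution of this kernel with an integrand $Y$ satisfying $|Y|\le v^\gamma$. The square of the kernel has integral at most $C\Lambda_z^{-1/2}$. The Burkholder–Davis–Gundy and Jensen inequalities then show that any integrand $Y'$ has a convolution $I'$ with

$$
\int|I'|^rd\mathbf m\le C_r\Lambda_z^{-r/4}\int|Y'|^rd\mathbf m\qquad(r\ge2).
$$

Apply this with $r=2$ to $Y1_{\{v>z\}}$ and with $r=p$ to $Y1_{\{v\le z\}}$. Since $\Lambda_z^{-1/4}=\eta^{1/4}z^{1-\gamma}$, Chebyshev's inequality bounds $\mathbf m\{|I|>z/4\}$ by the last term of (3.6). This proves (3.6).

For (3.7), note that $\int v^pd\mathbf m<\infty$ by the mass balance, and that

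$$
v^p\le(2z_0)^{p-1}v+2^p\sum_{z\ge z_0}z^p1_{\{v>z\}},
$$

where sums are over dyadic $z$. Insert (3.6). Because $2\gamma<p<\gamma p$, we have $\sum_zz^p\omega(v/z)\le Cv^p$. Fix $\eta$ so small that these terms contribute at most $\frac14\int v^pd\mathbf m$.

The function $y\mapsto y-g_k(y)/\Lambda_z$ is bounded above by its positive zero, which is $z\,[(k/z)^{p-q}/\eta]^{1/(p-1)}$. So the first set on the right of (3.6) is empty when $z>Ak$, if $A$ is large. For the other $z$, this set is contained in

$$
\{\mathcal R_z(v\wedge Az)>z/4\}\cup\{\mathcal R_z(v-Az)_+>z/4\}.
$$

The second of these has measure at most $4z^{-1}\int(v-Az)_+d\mathbf m$, and $\sum_zz^{p-1}(v-Az)_+\le CA^{1-p}v^p$. For large $A$, these terms also contribute at most $\frac14\int v^pd\mathbf m$. Move both contributions to the left and multiply by $k^{q-p}$. ∎

### 3.3. Proof of Theorem 2.3 for bounded data

**Proposition 3.5.** *For $f\in\mathcal B$, $T>0$ and every sequence of truncations,*

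$$
\lim_{k\to\infty}\limsup_{n\to\infty}E\big[\|u_n(T)-v_{n,k}(T)\|_1\wedge1\big]=0 .
$$

By Lemma 3.1 and monotone convergence, this implies that $u_n(T)\to u(T)$ in $L^1(\mathbb R)$, in probability, with $u$ given by (3.4).

*Proof.* Fix $\varepsilon>0$. Take $K$ from Lemma 3.2, put $L=2K+4$, and choose an integer $B$ with $B^a\ge L$. Set

$$
\ell_j=B^{-j}\sqrt T,\qquad h_j=\ell_j^{-a},\qquad 0\le j\le J .
$$

The integer $J$ is chosen in Step 4, independently of $n$. We take $n\ge Lh_J$.

*Step 1 (Deleting concentrations).* Call the intervals $[i\ell_j,(i+1)\ell_j)$, $i\in\mathbb Z$, the *$j$-intervals*. Call the points of $\ell_j^2\mathbb Z\cap(0,T]$ the *$j$-times*.

Let $U$ start from $f$ and follow the $\rho_n$-equation between $J$-times. At a $J$-time, go through the indices $j$ for which it is a $j$-time, in decreasing order. On every $j$-interval $I$ such that

$$
\int_I(U-h_j)_+\,dx\ge K\ell_j^D,
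$$

replace $U$ by $U\wedge h_j$. We call this a *$j$-deletion*, and let $N_j$ be their number.

By (P2), $U\le u_n$. The expected total deleted mass is at most $\|f\|_1$, so

$$
K\sum_{j=0}^J\ell_j^D\,EN_j\le\|f\|_1 . \tag{3.8}
$$

*Step 2 (The deletions are harmless).* Perform simultaneous $j$-deletions one at a time, in a fixed order of the intervals. For a deletion $e$ before time $T$, let $\lambda_e$ be the deleted mass. Let $w_e\ge0$ be the difference at time $T$ between the $\rho_n$-solutions started from the configurations just before and just after $e$. Then $u_n(T)-U(T-)=\sum_ew_e$.

A $j$-deletion before $T$ occurs no later than $T-\ell_j^2$. We may thus apply Lemma 3.2, conditionally on the past, to each deletion made when the total mass is at most $m=\|f\|_1/\varepsilon$. Also $P(\sup_t\|u_n(t)\|_1>m)\le\varepsilon$. For all large $n$, it follows that

$$
E\big[\|u_n(T)-U(T-)\|_1\wedge1\big]\le\varepsilon+\varepsilon E\sum_e\|\lambda_e\|_1\le\varepsilon(1+\|f\|_1). \tag{3.9}
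$$

*Step 3 (Few peaks remain).* We claim that

$$
\sum_{\substack{z\text{ dyadic}\\ h_0\le z\le h_J}}O(U,z)\le C_*\|f\|_1, \tag{3.10}
$$

where $C_*$ depends only on $\gamma$, $K$ and $B$, and not on $J$ or $n$.

Let $h_j\le z<B^ah_j$. Rescale so that $\ell_j=h_j=1$. This divides $O(U,z)$ by $\ell_j^D$ and preserves the form of $\mathcal R_z$. Now $1\le z\le B^a$ and $1\le\Lambda_z\le B^2/\eta$.

Let $c\in(0,1)$. Call a time *late* if the next $j$-time is at distance less than $c$. Call a $j$-interval $I$ *loaded* at time $s$ if $\int_I(U(s)\wedge1)\,dx\ge c$. Let $\mathcal L$ be the set of points $(s,x)$ such that $s$ is not late and the $j$-interval of $x$ is loaded at time $s$. Then

$$
U\wedge Az\le Az\big(1_{\mathcal L}+1_{\rm late}+(U\wedge1)1_{\rm not\ loaded}\big).
$$

We have $\mathcal R_z1_{\rm late}\le c(1+\Lambda_z)$. Since $\sum_I\sup_IG_t(x-\cdot)\le C(1+t^{-1/2})$, we also have

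$$
\mathcal R_z\big[(U\wedge1)1_{\rm not\ loaded}\big]\le Cc\,(1+\Lambda_z^{1/2}).
$$

Fix $c$, depending only on $\gamma$ and $B$, so that these two bounds add up to at most $1/(8A)$. Then Markov's inequality gives

$$
\mathbf m\{\mathcal R_z(U\wedge Az)>z/4\}\le\mathbf m\{\mathcal R_z1_{\mathcal L}>1/(8A)\}\le8A\,\mathbf m(\mathcal L).
$$

Suppose that $s$ is not late and that $I$ is loaded at time $s$. Let $t_1$ be the next $j$-time. Start a $\rho_n$-solution $y$ at time $s$ from $\theta(U(s)\wedge1)1_I$. By Lemma 3.3, with conditional probability at least $c'$, it stays below $L$ and satisfies $y(t_1)\ge K+1$ on $I$.

Before the $j$-deletions at time $t_1$, only deletions of index greater than $j$ can occur. They cut $U$ at levels at least $B^a\ge L$. So on this event they preserve the inequality $y\le U$, and a $j$-deletion occurs on $I$ at time $t_1$. Therefore

$$
c'\,P(I\text{ is loaded at time }s)\le P(\text{a $j$-deletion occurs on $I$ at time }t_1).
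$$

Integrating over $s$ and summing over $I$ gives $c'\,\mathbf m(\mathcal L)\le EN_j$. In the original units, $O(U,z)\le C\ell_j^DEN_j$. At most $1+\log_2B$ dyadic $z$ correspond to each $j$, so (3.10) follows from (3.8).

*Step 4 (Choosing the level of absorption).* Fix a dyadic $z_0\ge\max(4\|f\|_\infty,h_0)$. Let $k_1<\dots<k_N$ be consecutive dyadic numbers, and choose $J$ with $h_J\ge Ak_N$.

For each $k$, let $V_k$ solve (3.2), except that whenever $U$ undergoes a $j$-deletion on $I$, we replace $V_k$ by $V_k\wedge h_j$ on $I$. By (P2),

$$
V_k\le U\qquad\text{and}\qquad V_k\le v_{n,k}.
$$

Each deletion removes no more mass from $V_k$ than from $U$. The two mass balances therefore give

$$
E\|U(T-)-V_k(T-)\|_1\le\int g_k(V_k)\,d\mathbf m .
$$

Apply (3.7) with $O(V_k,z)\le O(U,z)$, and average over $k_1,\dots,k_N$. Since the sum of $(z/k)^{p-q}$ over dyadic $k\ge z/A$ is bounded, (3.10) yields

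$$
\frac1N\sum_{i=1}^N\int g_{k_i}(V_{k_i})\,d\mathbf m\le Ck_1^{q-p}z_0^{p-1}T\|f\|_1+\frac{CC_*}N\|f\|_1 .
$$

Choose $k_1$ and $N$ so that the right side is at most $\varepsilon$. This choice does not involve $n$ or $J$.

For each large $n$, there is then an index $i$ with $E\|U(T-)-V_{k_i}(T-)\|_1\le\varepsilon$. For every $k\ge k_N$ we have $V_{k_i}\le v_{n,k}\le u_n$. Together with (3.9), this gives

$$
\limsup_{n\to\infty}E\big[\|u_n(T)-v_{n,k}(T)\|_1\wedge1\big]\le\varepsilon(2+\|f\|_1).\qquad∎
$$

## 4. Loss of mass and moments

### 4.1. Proof of Theorem 2.6

Let $\phi_\ell(x)=\ell/[\pi(\ell^2+x^2)]$. This kernel satisfies

$$
|\phi_\ell'|\le\phi_\ell/\ell,\qquad|\phi_\ell''|\le2\phi_\ell/\ell^2,\qquad\tfrac12\le\phi_{2\ell}/\phi_\ell\le2 .
$$

Theorem 2.6 is immediate from part (ii) of the next lemma.

**Lemma 4.1.** *Let $v$ be a weak solution on $[0,T]$ with absorption $b$ and nonzero data $f\in\mathcal B$. Put $X_\ell(t)=\phi_\ell*v(t)$. Then:*

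*(i) $\int v^{2\gamma}d\mathbf m\le C_\gamma T^{D/2}\|f\|_1$;*

*(ii) $\int b\,d\mathbf m\ge c>0$, where $c$ depends only on $\gamma$, $f$ and $T$;*

*(iii) $\int X_\ell1_{\{X_\ell>\delta\ell^{-a}\}}d\mathbf m\le C_{\gamma,\delta}\,\ell^2\|f\|_1$ for all $\delta,\ell>0$.*

*Proof.* Write $X=X_\ell$. For fixed $x$, this is a continuous semimartingale. Its drift is at least $-\ell^{-2}X-\phi_\ell*b$, and its quadratic variation has density $Q=\phi_\ell^2*v^{2\gamma}$. Since $(2\gamma-2)/(2\gamma-1)>1/2$, Hölder's inequality gives $Q\ge c_0X^{2\gamma}/\ell$.

Let $\Psi$ be convex and $C^2$, with $\Psi(0)=0$ and $0\le\Psi'\le1$. Apply Itô's formula, take expectations and integrate over $x$:

$$
E\!\int\Psi(X(t))+E\!\int_0^t\!\!\int b\ \ge\ \int\Psi(X(0))+E\!\int_0^t\!\!\int\Big[\tfrac12\Psi''(X)Q-\ell^{-2}X\Psi'(X)\Big]. \tag{4.1}
$$

The left side is at most $\|f\|_1$, by the mass balance. Until (i) is proved, we use these inequalities up to the time when $\iint(v+v^{2\gamma}+b)$ reaches a large level, and then let that level tend to infinity.

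Our main choice is

$$
\Psi_\ell'(y)=\exp\big(-\beta\,\ell^{-1}y^{-(2\gamma-2)}\big),\qquad \beta=\frac4{c_0(2\gamma-2)} .
$$

Then $\Psi_\ell''(X)Q\ge4\ell^{-2}X\Psi_\ell'(X)$. So the bracket in (4.1) is at least $\frac14\Psi_\ell''(X)Q$, and

$$
\ell^{-2}\int X\Psi_\ell'(X)\,d\mathbf m\le\frac14\int\Psi_\ell''(X)Q\,d\mathbf m\le\|f\|_1 . \tag{4.2}
$$

This proves (iii), because $\Psi_\ell'(\delta\ell^{-a})=\exp(-\beta\delta^{2-2\gamma})$.

For (i), put $Y_\ell=\ell^aX_\ell$. If $1<Y_\ell(t,y)\le4$, then $e^{-1}\le Y_\ell(t,x)\le4e$ for $|x-y|\le\ell$. At these points, $\Psi_\ell''(X)\ge c\ell^a$ and $\phi_\ell^2(x-y)\ge c\ell^{-2}$. Thus (4.2) implies

$$
\int v^{2\gamma}1_{\{1<Y_\ell\le4\}}d\mathbf m\le C\ell^D\|f\|_1 . \tag{4.3}
$$

At the scale $\ell_0=\sqrt T$, use instead $\Psi'(y)=1-\exp(-\ell_0^ay)$. Then (4.1) gives $\int\Psi''(X)Q\,d\mathbf m\le4\|f\|_1$, and the same argument yields

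$$
\int v^{2\gamma}1_{\{Y_{\ell_0}\le1\}}d\mathbf m\le C\ell_0^D\|f\|_1 .
$$

By Lebesgue's differentiation theorem, $Y_\ell\to0$ a.e. as $\ell\to0$. Also $Y_\ell\le4Y_{\ell/2}$. So at almost every point, either $Y_{\ell_0}\le1$, or $1<Y_\ell\le4$ for some $\ell=2^{-i}\ell_0$. Summing (4.3) over $i\ge0$ proves (i), since $D>0$.

For (ii), let $F(t)=E\int\Psi_\ell(X(t))dx$ and $\bar b=\int b\,d\mathbf m$. By (i), inequality (4.1) now holds without stopping. Since $y\Psi_\ell'(y)\ge\Psi_\ell(y)$, it gives

$$
F(t)\ge F(0)-\bar b+\ell^{-2}\int_0^tF(s)\,ds .
$$

As $F(T)\le\|f\|_1$, Gronwall's lemma yields $\bar b\ge F(0)-e^{-T/\ell^2}\|f\|_1$.

There is $c_1>0$ such that, for all small $\ell$, we have $\phi_\ell*f\ge2c_1$ on a set of measure at least $c_1$. Hence $F(0)\ge c_1^2\Psi_\ell'(c_1)=c_1^2e^{-C/\ell}$. For small $\ell$, this exceeds $e^{-T/\ell^2}\|f\|_1$. ∎

### 4.2. Proof of Theorem 2.7(1) and (2)

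*Proof of (1).* Lemma 4.1(i) and monotone convergence give the bound on $u^{2\gamma}$. They also show that $v_k\to u$ in $L^1(\mathbf m)$ and $v_k^\gamma\to u^\gamma$ in $L^2(\mathbf m)$.

Put $\kappa_k=g_k(v_k)\,dt\,dx$. For $\varphi\in C_c^\infty([0,\infty)\times\mathbb R)$,

$$
\int\varphi\,d\kappa_k=\langle f,\varphi(0)\rangle+\iint v_k\big(\partial_t+\tfrac12\partial_x^2\big)\varphi+\iint v_k^\gamma\varphi\,dW .
$$

The right side converges in $L^1(\Omega)$. So along a subsequence, $\kappa_k$ converges vaguely a.s. to a measure $\kappa$, and $(u,\kappa)$ satisfies the same identity.

Take expectations, and let $\varphi(t,x)$ tend to a function $\chi(t)$ by removing a spatial cutoff. We get

$$
E\int\chi\,d\kappa=\chi(0)\|f\|_1+\int\chi'(t)\,E\|u(t)\|_1dt=\lim_kE\int\chi\,d\kappa_k .
$$

The upper bound on $E\kappa$ follows. For the lower bound, take $\chi\ge0$ equal to $1$ on $[0,T/2]$ and supported in $[0,T)$, and apply Lemma 4.1(ii) on $[0,T/2]$. ∎

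*Proof of (2).* Let $v=v_k$ and $S=\sup_{z>0}z^q\,\mathbf m\{v>z\}$. This is finite because $v\in L^1(\mathbf m)\cap L^p(\mathbf m)$. Since $2\gamma<q<\gamma p$, we have $\int\omega(v/z)d\mathbf m\le CSz^{-q}$. Fix $\eta$ so small that the last term of (3.6) is at most $\frac12Sz^{-q}$.

Put $\ell=z^{-1/a}$, so that $\ell^2=z^{1-q}$. We have $G_t\le C(\ell/\sqrt t+\sqrt t/\ell)\phi_\ell$. Hence $\mathcal R_zv$ is at most the convolution in time of $X_\ell$ with a nonnegative kernel of integral $C_\eta$. With $\delta=1/(4C_\eta)$, Lemma 4.1(iii) gives

$$
\mathbf m\{\mathcal R_zv>z/2\}\le\frac{4C_\eta}z\int X_\ell1_{\{X_\ell>\delta z\}}d\mathbf m\le Cz^{-q}\|f\|_1 .
$$

Thus $z^q\mathbf m\{v>z\}\le C\|f\|_1+S/2$ for $z\ge4\|f\|_\infty$. For smaller $z$, Markov's inequality gives the bound $(4\|f\|_\infty)^{q-1}T\|f\|_1$. So $S$ is bounded uniformly in $k$, which proves the upper bound for $u$.

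For the lower bound, return to the constants of (3.7). Since $v_k\wedge Az\le z/8+Az1_{\{u>z/8\}}$, we have

$$
O(v_k,z)\le8Az^q\,\mathbf m\{u>z/8\}\le C .
$$

By Lemma 4.1(ii), the left side of (3.7) is at least a constant $c>0$ that does not depend on $k$. On the right side, the first term tends to $0$. The terms with $z\le k/A'$ add up to less than $c/2$ if $A'$ is large. The remaining terms add up to at most $Ck^q\mathbf m\{u>k/(8A')\}$. This last quantity is therefore bounded below for all large $k$. ∎

## 5. Rough initial data and singular times

### 5.1. Short-time regularity

The next lemma is a local existence statement for subcritical data; see [1] for a general theory of this kind. We need its uniformity in the truncation.

**Lemma 5.1.** *Let $0\le\alpha<a/2$, $\sigma=\frac14-\alpha(\gamma-1)>0$ and $r>\max(6,1/\sigma)$. There are $\varepsilon_0$ and $C$, depending only on $\gamma,\alpha,r$, with the following property. Suppose that $\mu$ is finite, that $J_0(t,\cdot)\le\delta t^{-\alpha}$ for $0<t\le s\le1$, and that $\varepsilon:=\delta^{\gamma-1}s^\sigma\le\varepsilon_0$. Then, for every truncation, there is an event $\Omega_0\in\mathcal F_s$ on which $u_n(t,\cdot)\le2\delta t^{-\alpha}$ for all $t\le s$, and*

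$$
P(\Omega_0^c)\le C\varepsilon^r\delta^{-1}s^{-1/2}\|\mu\|_1,\qquad E\big[\|u_n(s)-J_0(s)\|_1;\Omega_0\big]\le C\varepsilon\|\mu\|_1 .
$$

*Proof.* Put $b(t)=2\delta t^{-\alpha}$ and $\varepsilon_t=\delta^{\gamma-1}t^\sigma$. Let $\hat u=J_0+\hat I$ solve the equation with the Lipschitz coefficient $\rho_n(\hat u\wedge b(t))$. This coefficient is bounded by $b(t)^{\gamma-1}|\hat u|$.

Suppose that a Picard iterate has $L^r(\Omega)$ norm at most $2J_0$. By the Burkholder–Davis–Gundy inequality and Lemma A.2, the next stochastic convolution has squared $L^r(\Omega)$ norm at most

$$
CJ_0^2(t,x)\int_0^tb(t')^{2\gamma-2}\sqrt{\frac t{t'(t-t')}}\,dt'=C\varepsilon_t^2J_0^2(t,x).
$$

For small $\varepsilon_0$, induction and passage to the limit give

$$
(E|\hat I|^r)^{1/r}\le C\varepsilon_tJ_0\le J_0 . \tag{5.1}
$$

Let $t\le s/4$. For $t'\in[2t,4t]$, write $\hat I(t')=G_{t'-t}*\hat I(t)+I'(t')$. The first term is at most $t^{-1/(2r)}\|\hat I(t)\|_r$ in absolute value, and Lemma A.1 applies to the second. Using (5.1) and $\int J_0^r\,dx\le b^{r-1}\|\mu\|_1$ in both, we obtain

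$$
E\sup_{[2t,4t]\times\mathbb R}|\hat I|^r\le Ct^{-1/2}\varepsilon_t^r\,b(t)^{r-1}\|\mu\|_1 .
$$

Let $\Omega_0$ be the event that $|\hat I(t,x)|\le b(t)/2$ for all $t\le s$ and all $x$. Chebyshev's inequality, summed over $t=2^{-i}s$ with $i\ge2$, gives the bound on $P(\Omega_0^c)$. On $\Omega_0$ we have $\hat u\le b$, so $\hat u=u_n$ by (P3). The last bound follows from (5.1). ∎

### 5.2. Proof of Theorem 2.3

Call $\mu$ *good* if $u_n^\mu(t)$ converges, for each $t>0$, to a limit that does not depend on the truncations. By (3.1), if $\mu_i\uparrow\mu\in\mathcal M_{H,+}$ and each $\mu_i$ is good, then so is $\mu$. Proposition 3.5 shows that every $f\in\mathcal B$ is good.

*Step 1 (The measure $\mu_>$).* Suppose first that $\mu$ is finite and that $\mu(I)\le C|I|^d$ for all intervals $I$, where $D<d\le1$. Then $J_0\le\delta t^{-\alpha}$ for some $\delta$, with $\alpha=(1-d)/2<a/2$. By Lemma 5.1,

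$$
\lim_{s\downarrow0}\ \sup_{n,\rho_n}E\big[\|u_n^\mu(s)-J_0(s)\|_1\wedge1\big]=0 . \tag{5.2}
$$

Apply (3.1) from time $s$ on. It shows that $u_n^\mu(t)$ is close, uniformly over all truncations, to the solution started at time $s$ from $J_0(s)\in\mathcal B$. Hence $\mu$ is good. By (5.2), also $u^\mu(s)\to\mu$ vaguely, in probability.

For a general $\mu$, the measure $\mu_>$ is the increasing limit of the restrictions $\mu_i$ of $\mu$ to the sets

$$
\{|x|\le i:\ \mu([x-r,x+r])\le r^{D+1/i}\text{ for all }r\le1/i\}.
$$

For large $i$, these restrictions are of the type just treated. So $\mu_>$ is good. For $\varphi\in C_c(\mathbb R)$, (3.1) gives

$$
E\big|\langle u^{\mu_>}(s)-u^{\mu_i}(s),\varphi\rangle\big|\le\int G_s*|\varphi|\,d(\mu_>-\mu_i).
$$

By (1.2), this tends to $0$ as $i\to\infty$, uniformly in $s\le1$. Hence $u^{\mu_>}(s)\to\mu_>$.

*Step 2 (The measure $\mu_<$).* By (3.1), we may assume that $\mu$ is finite. The density theorem [14, Corollary 2.14] shows that

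$$
\limsup_{r\downarrow0}r^{-D}\mu_<([x-r,x+r])=\infty\qquad\text{for $\mu_<$-a.e. }x .
$$

Fix $t,\varepsilon>0$, and take $K$ from Lemma 3.2. By Vitali's covering theorem [14, Theorem 2.8], there are finitely many disjoint intervals $I$, with $|I|^2\le t$ and $\mu_<(I)\ge K|I|^D$, that cover all but $\varepsilon$ of the mass of $\mu_<$.

Remove the measures $\mu_<|_I$ one at a time, using Lemma 3.2, and remove the rest using (3.1). This gives

$$
\limsup_{n\to\infty}E\big[\|u_n^\mu(t)-u_n^{\mu_>}(t)\|_1\wedge1\big]\le\varepsilon\|\mu\|_1+\varepsilon .
$$

Thus $\mu$ is good and $u^\mu=u^{\mu_>}$. This proves the convergence and (1).

*Step 3 (The remaining properties).* Property (2) follows from (P2) and Fatou's lemma, and (4) follows from (P3).

For (3), note that $u_n(s)$ and $u(s)$ both have mean at most $J_0(s)$. So $u(s)\in\mathcal M_{H,+}$ a.s., and for every $R$,

$$
\int|u_n(s)-u(s)|\,\big(G_{t-s}*1_{[-R,R]}\big)\,dx\longrightarrow0\quad\text{in probability}.
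$$

Now apply (3.1) from time $s$ on. ∎

### 5.3. Proof of Theorem 2.7(3)

Off $\Sigma\times\mathbb R$, we have $g_k(v_k)\le k^{q-p}u^p\to0$ locally uniformly. So $\kappa$ is carried by $\Sigma\times\mathbb R$.

Fix $r_0\in(2\gamma-2,q)$ and put $\alpha=1/(2r_0)<a/2$. Then $\|G_t*h\|_\infty\le t^{-\alpha}\|h\|_{r_0}$. Let $\sigma$ be as in Lemma 5.1, and fix $\zeta\in(0,\sigma)$. For small $s$, define $\delta\ge1$ by $\delta^{\gamma-1}s^\sigma=s^\zeta$.

Fix $t$, and suppose that $\|u(t)\|_{r_0}\le\delta$. Apply Lemma 5.1, with a large $r$, to the $\rho_n$-solution started at time $t$ from $u(t)$. Outside an event of conditional probability at most $Cs\|u(t)\|_1$, this solution is bounded by $2\delta(t'-t)^{-\alpha}$ for $t'\in(t,t+s]$.

By (P2) and (P3), it dominates $v_k$ on the event that $v_k\le n$ up to time $t+s$. Letting $n\to\infty$ and then $k\to\infty$, we find

$$
P\big(\Sigma\cap(t,t+s)\ne\emptyset\big)\le\delta^{-r_0}E\|u(t)\|_{r_0}^{r_0}+Cs\|f\|_1 .
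$$

Integrate over $t\in[0,T]$ and use Theorem 2.7(2). The expected number of intervals of length $s$ needed to cover $\Sigma\cap[s,T]$ is then at most $C(s^{-1}\delta^{-r_0}+1)$.

Here $\delta^{-r_0}=s^{r_0(\sigma-\zeta)/(\gamma-1)}$. As $r_0\uparrow q$ and $\zeta\downarrow0$, the exponent tends to

$$
\frac q{4\gamma-4}-\frac12=1-\frac D2 .
$$

Hence $\dim_H\Sigma\le D/2$ a.s. ∎

## Appendix

**Lemma A.1.** *Let $r>6$, let $Y\in L^r(\mathbf m)$ be predictable, and let $I(t,x)=\int_0^t\!\int G_{t-s}(x-y)Y(s,y)\,W(ds,dy)$. Then $I$ has a version in $C([0,T];C_0(\mathbb R))$, and*

$$
E\sup_{[0,T]\times\mathbb R}|I|^r\le C_rT^{(r-6)/4}\int|Y|^rd\mathbf m .
$$

*Proof.* We use the factorization method [10], as in [19]. Fix $\beta\in(\frac3{2r},\frac14)$, and let $Z$ be the stochastic convolution of $Y$ with $t^{-\beta}G_t$. Then

$$
I(t)=\frac{\sin\pi\beta}\pi\int_0^t(t-s)^{\beta-1}G_{t-s}*Z(s)\,ds .
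$$

Since $\|G_t*h\|_\infty\le t^{-1/(2r)}\|h\|_r$, Hölder's inequality gives the continuity and the bound $\sup|I|^r\le CT^{\beta r-3/2}\iint|Z|^r$. The Burkholder–Davis–Gundy and Young inequalities give $\int|Z|^rd\mathbf m\le CT^{r/4-\beta r}\int|Y|^rd\mathbf m$. ∎

**Lemma A.2.** *For $\mu\in\mathcal M_{H,+}$ and $0<s<t$,*

$$
\int G_{t-s}^2(x-y)J_0^2(s,y)\,dy\le\sqrt{\frac t{4\pi s(t-s)}}\,J_0^2(t,x).
$$

*Proof.* Put $\tau=s(t-s)/t$. Then $G_{t-s}(x-y)G_s(y-z)=G_t(x-z)G_\tau(y-m_z)$, where $m_z=(sx+(t-s)z)/t$. Expand $J_0^2(s,y)$ as a double integral against $\mu$, and use $\int G_\tau(y-m)G_\tau(y-m')\,dy\le(4\pi\tau)^{-1/2}$. ∎
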